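\documentclass[11pt, notitlepage]{article}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}
\usepackage{parskip}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\De}{\Delta}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ov}{\overline}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\def\QED{\hfill {$\square$}\goodbreak \medskip}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{The strong comparison principle for $p$-Laplace and $(p,q)$-Laplace equations with a non-vanishing source, for all exponents}
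\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study ordered weak solutions $u\le v$ of
\[ -\De_p u=F(x,u,\na u)\quad\text{in a domain }\Om\subset\R^N, \]
and of nonhomogeneous equations such as those driven by $-\De_p-\De_q$. When $F$ is locally Lipschitz and does not vanish, we prove that either $u\equiv v$ or $u<v$ in $\Om$, for every $1<p<\infty$. This removes the restriction on $p$ from the strong comparison principle of Damascelli and Sciunzi. We also obtain the strong maximum principle for directional derivatives of solutions for all $1<p\le2$. For positive sources which are only bounded and measurable, we prove that the comparison principle holds if $p\ge2$ and fails if $p<3/2$ and $N\ge3$. Finally, we show that for $p\le 3/2$ the Harnack inequality for differences of solutions is false even when $F\equiv1$. The positive results apply to $(p,q)$-Laplace problems with singular nonlinearities.
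\medskip

\noindent\textbf{Key words:} strong comparison principle, $p$-Laplacian, nonhomogeneous operators, singular equations, critical set, Harnack inequality.
\medskip

\noindent\textit{2020 Mathematics Subject Classification:} 35B51, 35B50, 35J92, 35J62, 35J75.
\end{abstract}

\section{Introduction}
We are concerned with the strong comparison principle for the equation
\[ (E)\qquad -\dv A(x,\na u)=F(x,u,\na u)\quad\text{in }\Om, \]
where $\Om\subset\R^N$, $N\ge2$, is open and connected. The question is whether two solutions $u\le v$ which meet at one point must coincide. The model cases are $-\De_pu=F(u)$, where $\De_pu=\dv(|\na u|^{p-2}\na u)$, and the singular problem
\[ (P_\la)\qquad -\De_pu-\De_qu=\la f(x)u^{-\delta}+g(x,u),\quad u>0\ \text{ in }\Om, \]
with $1<q<p$ and $\la,\delta>0$. For $g=0$, Giacomoni, Kumar and Sreenadh \cite{GKS} obtained existence, weak comparison and regularity results for the Dirichlet problem associated with $(P_\la)$. They point to strong comparison as the further ingredient needed for multiplicity results. It is also a basic tool in the moving plane and sliding methods.

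Near a contact point at which the gradient is not zero, $v-u$ solves a uniformly elliptic equation, and the answer is classical; see Tolksdorf \cite{Tol} and Damascelli \cite{Dam}. The whole difficulty lies at critical points. One group of results avoids them through a global hypothesis. Guedda and V\'eron \cite{GV} excluded compact contact sets. Cuesta and Tak\'a\v c \cite{CT} treated zero Dirichlet data on a connected boundary, and gave counterexamples for $p>2$ in the presence of a zero order term. A second group requires a strict inequality between the two right-hand sides; see Arcoya and Ruiz \cite{AR} and, for singular problems, \cite{GST,PRR}.

The main local result is due to Damascelli and Sciunzi \cite{DS1,DS2}. For $-\De_pu=F(u)$ with $F$ positive and locally Lipschitz, they proved the strong comparison principle when
\begin{equation}\label{range} p>\frac{2N+2}{N+2}. \end{equation}
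In the same range they proved a strong maximum principle for the linearized operator, and used it to locate the critical points of solutions in symmetric convex domains. They regard $|\na u|^{p-2}$ as a weight and establish a Harnack inequality for $v-u$. Recently Le \cite{Le} improved their result for $p<2$, again by means of weighted Sobolev and weak Harnack inequalities. To the best of our knowledge, the problem has remained open for small $p$.

In this work we solve it for all $p>1$. We assume that $A$ is continuous on $\Om\times\R^N$ and of class $C^2$ on $\Om\times(\R^N\setminus\{0\})$, and that there is $m>1$ with the following property. For every $\Om'\Subset\Om$ and $R>0$ there are $\nu,\La>0$ such that, for $x\in\Om'$, $0<|\xi|\le R$ and $\zeta\in\R^N$,
\begin{enumerate}
\item[(A1)] $D_\xi A(x,\xi)\zeta\cdot\zeta\ge\nu|\xi|^{m-2}|\zeta|^2$,
\item[(A2)] $|D_x^jD_\xi^iA(x,\xi)|\le\La|\xi|^{m-1-i}$ whenever $i+j\le2$.
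\end{enumerate}
The $p$-Laplacian satisfies these conditions with $m=p$. The $(p,q)$-Laplacian satisfies them with $m=q$, and so does the double phase field $|\xi|^{q-2}\xi+a(x)|\xi|^{p-2}\xi$ with $0\le a\in C^2(\Om)$.

\begin{Definition}
A function $u\in C^1(\Om)$ is a subsolution (resp. supersolution) of $(E)$ if
\[ \int_\Om A(x,\na u)\cdot\na\varphi\le\ (\text{resp.}\ge)\ \int_\Om F(x,u,\na u)\varphi\qquad\text{for all }0\le\varphi\in C_c^\infty(\Om). \]
It is a solution if both inequalities hold.
\end{Definition}

Our main result is the following.

\begin{Theorem}\label{main}
Let $m>1$, let $J\subset\R$ be an open interval and let $F$ be locally Lipschitz on $\Om\times J\times\R^N$. Let $u,v:\Om\to J$ be a subsolution and a supersolution of $(E)$ with $u\le v$. Then
\[ \na u(x)=0\quad\text{and}\quad F(x,u(x),0)=0\qquad\text{at every }x\in\Om\cap\pa\{u<v\}. \]
In particular, if $F(x,u(x),0)\ne0$ in $\Om$, then either $u\equiv v$ or $u<v$ in $\Om$.
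\end{Theorem}

No boundary condition is imposed, and neither function has to be a solution. The next theorem is the counterpart for derivatives. For the $p$-Laplacian with $F>0$ in the range \eqref{range}, which includes all $p>2$, this statement is contained in \cite{DS2}.

\begin{Theorem}\label{deriv}
Let $A=A(\xi)$ and $1<m\le2$. Let $u:\Om\to J$ solve $-\dv A(\na u)=F(u)$, where $F$ is locally Lipschitz on $J$ and $F(u(x))\neq0$ whenever $\na u(x)=0$. If $e$ is a unit vector and $\pa_eu\ge0$ in $\Om$, then either $\pa_eu\equiv0$ or $\pa_eu>0$ in $\Om$.
\end{Theorem}

In \cite{GKS} the weight $f$ is only locally bounded, so it is natural to ask whether the Lipschitz dependence on $x$ is needed. The answer depends on the exponent.

\begin{Theorem}\label{meas}
Let $m\ge2$. Let $u\in C^1(\Om)$ and $v\in C^{1,\alpha}_{loc}(\Om)$ satisfy $u\le v$ and
\[ -\dv A(x,\na u)=f_1,\qquad -\dv A(x,\na v)=f_2,\qquad f_1,f_2\in L^\infty_{loc}(\Om). \]
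Suppose that on each compact subset of $\Om$ we have $f_2\ge c$ and $f_1-f_2\le C(v-u)$ a.e., for some $c,C>0$. Then either $u\equiv v$ or $u<v$ in $\Om$.
\end{Theorem}

\begin{Theorem}\label{counter}
\begin{enumerate}
\item[(i)] Let $1<p\le3/2$, $N\ge2$ and $Q=(-1,1)^N$. There are solutions $u$ and $v_j>u$ of $-\De_pu=1$ in $Q$, with $v_j\to u$ in $C^1_{loc}(Q)$, and a closed cube $Q'\subset Q$ such that
\[ \frac{\inf_{Q'}(v_j-u)}{\|v_j-u\|_{L^1(Q')}}\longrightarrow0. \]
\item[(ii)] Let $1<p<3/2$ and $N\ge3$. There are a box $\Om\subset\R^N$, a function $f\in L^\infty(\Om)$ with $\operatorname{ess\,inf}f>0$, and solutions $u,v\in C^{1,\alpha}_{loc}(\Om)$ of $-\De_pu=f$ such that $u\le v$, $u\not\equiv v$, and $u=v$ on a segment in $\Om$.
\end{enumerate}
\end{Theorem}

By part (i), Theorem \ref{main} cannot be reached through a Harnack inequality for $v-u$ when $p\le3/2$. By part (ii), positivity of the source is not enough without some regularity. We record two applications.

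\begin{Corollary}\label{cor1}
Let $f\in L^\infty_{loc}(\Om)$ be positive and locally bounded away from zero, and let $g\ge0$ be locally Lipschitz on $\Om\times(0,\infty)$. Assume that $f$ is locally Lipschitz or that $q\ge2$. If $u\le v$ solve $(P_{\la_1})$ and $(P_{\la_2})$ respectively, with $\la_1\le\la_2$, then either $u<v$ in $\Om$, or $u\equiv v$ and $\la_1=\la_2$.
\end{Corollary}

\begin{Corollary}\label{cor2}
Let $1<p\le2$, and let $\Om$ be bounded, convex and symmetric about the coordinate hyperplanes. Let $u\in C^1(\Om)\cap C(\ov\Om)$ be a positive solution of $-\De_pu=F(u)$ vanishing on $\pa\Om$, with $F>0$ locally Lipschitz on $(0,\infty)$. Suppose that $x_i\pa_iu\le0$ for all $i$. Then the origin is the only critical point of $u$ in $\Om$, and $u\in C^2(\Om\setminus\{0\})$.
\end{Corollary}

The monotonicity assumed here is the conclusion of the moving plane method; see \cite{DP}.

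\begin{Remark}
We do not treat contact at critical points where $F$ vanishes. This excludes $p$-harmonic functions, for which the strong comparison principle is known in the plane \cite{Man}. We also leave open the case of measurable positive sources when $3/2\le p<2$, and when $p<2$ and $N=2$.
\end{Remark}

The proof of Theorem \ref{main} uses no weighted inequality. We estimate $u(x)-v(y)$ for pairs of points joined by a segment in the closure of $\{u<v\}$, by doubling the variables as in Ishii and Lions \cite{IL}. Comparison with translates is in the spirit of Caffarelli \cite{Caf}, and giving unequal weights to the equations at different points is familiar from concavity principles \cite{Kor}. Here a slightly larger weight at $y$ produces a gain proportional to $F$, at a cost which is negligible near a critical point. The penalization is a line integral, which prevents the optimal segment from meeting the contact set. In Theorem \ref{meas}, the idea that a positive source yields a weighted Sobolev inequality comes from \cite{DS1}. The example in Theorem \ref{counter}(ii) rests on the screening effect of many small obstacles \cite{CM}. In our case the obstacles are critical sets of the solution itself.

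The paper is organized as follows. Section 2 contains the proof of Theorem \ref{main}. In Section 3 we prove Theorem \ref{deriv} and Corollary \ref{cor2}. Section 4 deals with Theorem \ref{meas} and Corollary \ref{cor1}, and Section 5 with Theorem \ref{counter}.

\section{Strong comparison principle}
We use the standard consequences of (A1) and (A2): locally in $x$ and for bounded $\xi,\zeta$,
\begin{equation}\label{mono}
\begin{aligned}
(A(x,\xi)-A(x,\zeta))\cdot(\xi-\zeta)&\ge c(|\xi|+|\zeta|)^{m-2}|\xi-\zeta|^2,\\
|A(x,\xi)-A(x,\zeta)|&\le C(|\xi|+|\zeta|)^{m-2}|\xi-\zeta|.
\end{aligned}
\end{equation}
In this section $u,v$ are as in Theorem \ref{main}, and
\[ D=\{u<v\},\qquad Z=\Om\setminus D. \]
The first two lemmas are well known; see \cite{Dam} and \cite{JLM} respectively.

\begin{Lemma}\label{crit}
We have $\na u=\na v=0$ on $\Om\cap\pa D$.
\end{Lemma}
\textbf{Proof.} At a point $x\in Z$ the function $w=v-u$ has a minimum, so $\na u(x)=\na v(x)$. If this vector is not zero, then near $x$
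\[ -\dv(B\na w)+C|\na w|+Cw\ge0,\qquad B=\int_0^1D_\xi A(\cdot,\na u+\theta\na w)\,d\theta, \]
and $B$ is bounded and uniformly elliptic. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, $w\equiv0$ near $x$. Hence $x\notin\pa D$.\QED

Let $a(x,\xi)$ be the symmetric part of $D_\xi A(x,\xi)$, and put
\[ G(x,r,\xi)=F(x,r,\xi)+\sum_i(\pa_{x_i}A^i)(x,\xi). \]
We write $\ov J^{2,\pm}$ for the closed second order semijets of \cite{CIL}.

\begin{Lemma}\label{visc}
If $(\xi,X)\in\ov J^{2,+}u(x)$ and $\xi\ne0$, then $-\tr(a(x,\xi)X)\le G(x,u(x),\xi)$. If $(\zeta,Y)\in\ov J^{2,-}v(y)$ and $\zeta\ne0$, then $-\tr(a(y,\zeta)Y)\ge G(y,v(y),\zeta)$.
\end{Lemma}
\textbf{Proof.} By continuity it suffices to consider $\psi\in C^2$ touching $u$ strictly from above at $x$, with $\na\psi(x)=\xi$ and $D^2\psi(x)=X$. If the inequality fails, then $-\dv A(\cdot,\na\psi)>F(\cdot,u,\na u)$ in a small ball about $x$. For small $\e>0$ the function $(u-\psi+\e)^+$ has compact support in this ball. Using it as a test function contradicts \eqref{mono}. The proof for $v$ is the same.\QED

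The following two-point estimate is the main step.

\begin{Proposition}\label{key}
Suppose that $\ov B:=\ov{B_R(0)}\subset\Om$ and $F_0:=F(0,u(0),0)>0$. Let $k$ be an even integer with $(k-1)(m-1)>2$. Then there is $K>0$ such that
\begin{equation}\label{two}
u(x)-v(y)\le\int_{[x,y]}|z|^k\,d\mathcal H^1(z)+K|x-y|^{k+1}
\end{equation}
whenever the segment $[x,y]$ is contained in $\ov D\cap\ov B$.
\end{Proposition}
\textbf{Proof.} Consider the compact set $\Sigma=\{(x,y):[x,y]\subset\ov D\cap\ov B\}$ and the polynomial
\[ \Pi(x,y)=\int_0^1|y+\theta(x-y)|^k\,d\theta. \]
Suppose that \eqref{two} fails for every $K$. Then
\[ \mu=\mu_K:=\sup_{(x,y)\in\Sigma,\ x\ne y}\Big(\frac{u(x)-v(y)}{|x-y|}-\Pi(x,y)-K|x-y|^k\Big)>0. \]
The supremum is finite, since $u(x)-v(y)\le u(x)-u(y)\le C|x-y|$. Below, $C$ denotes constants independent of $K$.

\textbf{Step I}: \emph{The supremum is attained, near the origin.} Let $(x_j,y_j)\in\Sigma$ satisfy $u(x_j)>v(y_j)$ and $|x_j-y_j|\to0$. Every limit point of $x_j$ lies in $\ov D\cap Z\subset\pa D$, where $\na u=0$ by Lemma \ref{crit}. Hence
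\begin{equation}\label{obs}
0<\frac{u(x_j)-v(y_j)}{|x_j-y_j|}\le\frac{u(x_j)-u(y_j)}{|x_j-y_j|}\longrightarrow0.
\end{equation}
Since $\mu>0$, a maximizing sequence therefore stays away from the diagonal. So the supremum is attained at some $(\bar x,\bar y)$ with $t:=|\bar x-\bar y|>0$. Set
\[ s=\mu+\Pi(\bar x,\bar y)+(k+1)Kt^k,\qquad\e=t\,s^{-1/k}\le K^{-1/k}. \]
As $Kt^k\le C$, we have $t\to0$ when $K\to\infty$. Then \eqref{obs} gives $\mu+\Pi(\bar x,\bar y)+Kt^k\to0$. Consequently
\[ s\to0,\qquad\bar x\to0,\qquad\bar y\to0\qquad\text{as }K\to\infty. \]
From now on $K$ is large. The function
\[ \phi(x,y)=|x-y|\big(\mu+\Pi(x,y)\big)+K|x-y|^{k+1} \]
satisfies $u(x)-v(y)\le\phi(x,y)$ on $\Sigma$, with equality at $(\bar x,\bar y)$.

\textbf{Step II}: \emph{The segment $[\bar x,\bar y]$ lies in $D$.} Suppose that it contains a point $z\in Z$, so that $z\in\pa D$. The first term of $\phi$ is a line integral, hence additive along the segment. The second term is strictly superadditive. If $z$ is not an endpoint, then, since $u(z)=v(z)$,
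\[ \phi(\bar x,\bar y)=\big(u(\bar x)-v(z)\big)+\big(u(z)-v(\bar y)\big)\le\phi(\bar x,z)+\phi(z,\bar y)<\phi(\bar x,\bar y), \]
which is absurd. If $z=\bar x$, then for $x\in[\bar x,\bar y]$,
\[ u(x)-v(\bar y)\le\phi(x,\bar y)\le\phi(\bar x,\bar y)-\mu|x-\bar x|. \]
This says that $u(x)\le u(\bar x)-\mu|x-\bar x|$, contradicting $\na u(\bar x)=0$. In the same way $z=\bar y$ contradicts $\na v(\bar y)=0$.

Thus $(\bar x,\bar y)$ is an interior point of $\Sigma$, and a local maximum point of $u(x)-v(y)-\phi(x,y)$.

\textbf{Step III}: \emph{Derivatives of $\phi$ at $(\bar x,\bar y)$.} By H\"older's inequality,
\[ |D\Pi|\le C\Pi^{1-1/k}\le Cs^{1-1/k},\qquad|D^2\Pi|\le Cs^{1-2/k}. \]
Put $e=(\bar x-\bar y)/t$. Then $\xi:=D_x\phi=se+tD_x\Pi$ and $\zeta:=-D_y\phi=se-tD_y\Pi$, so that
\begin{equation}\label{grad}
|\xi-se|+|\zeta-se|\le Cs\e.
\end{equation}
In particular the segment $[\xi,\zeta]$ lies in $\{s/2\le|\cdot|\le2s\}$. For $\alpha,\beta\in\R^N$, the second derivative of $\phi$ in the direction $(\alpha,\beta)$ is at most
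\[ (k+1)\frac st|\alpha-\beta|^2+Cs^{1-1/k}|\alpha-\beta|(|\alpha|+|\beta|)+Cts^{1-2/k}(|\alpha|^2+|\beta|^2). \]
We apply the theorem on sums \cite[Theorem 3.2]{CIL}. For every $\kappa>0$ it gives symmetric matrices $X,Y$ with $(\xi,X)\in\ov J^{2,+}u(\bar x)$, $(\zeta,Y)\in\ov J^{2,-}v(\bar y)$ and $\operatorname{diag}(X,-Y)\le D^2\phi+\kappa(D^2\phi)^2$. Choosing $\kappa$ small, depending on $K$, we obtain
\begin{equation}\label{sums}
X\alpha\cdot\alpha-Y\beta\cdot\beta\le\frac{Cs}{t}\Big(|\alpha-\beta|^2+\e^2(|\alpha|^2+|\beta|^2)\Big)\qquad\text{for all }\alpha,\beta\in\R^N.
\end{equation}

\textbf{Step IV}: \emph{Use of the equations.} Write
\[ a_1=a(\bar x,\xi),\quad a_2=a(\bar y,\zeta),\quad G_1=G(\bar x,u(\bar x),\xi),\quad G_2=G(\bar y,v(\bar y),\zeta). \]
By Step I and (A2), $G_2\to F_0$, so we may assume $G_2\ge F_0/2$. We have $0<u(\bar x)-v(\bar y)\le st$. Hence (A2), \eqref{grad} and the Lipschitz continuity of $F$ give
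\[ |G_1-G_2|\le C(t+s\e+s^{m-1}\e)\le C_1t, \]
because $s\e=ts^{1-1/k}$ and $s^{m-1}\e=ts^{m-1-1/k}$. Fix $M=(C_1+1)/F_0$ and set
\[ P=a_1^{1/2},\qquad Q=(1+Mt)\,a_2^{1/2}. \]
By Lemma \ref{visc},
\begin{equation}\label{gain}
\tr(PXP)-\tr(QYQ)\ge-G_1+(1+Mt)^2G_2\ge2MtG_2-C_1t\ge t.
\end{equation}
On the other hand, $cs^{m-2}I\le a_i\le Cs^{m-2}I$, and $|a_1-a_2|\le Cs^{m-2}(t+\e)$ by (A2) and \eqref{grad}. The square root is Lipschitz on the set of symmetric matrices $\ge cI$, and $t\le\e$. Therefore
\[ |P|+|Q|\le Cs^{(m-2)/2},\qquad|P-Q|\le Cs^{(m-2)/2}\e. \]
We take for $\alpha,\beta$ in \eqref{sums} the $i$-th columns of $P,Q$ and sum over $i$. This yields
\[ \tr(PXP)-\tr(QYQ)\le\frac Ct\,s^{m-1}\e^2=C\,t\,s^{m-1-2/k}. \]
Together with \eqref{gain}, we get $1\le Cs^{m-1-2/k}$. Since $m-1-2/k>0$ and $s\to0$, this is impossible for large $K$.\QED

\textbf{Proof of Theorem \ref{main}}: In view of Lemma \ref{crit}, we must exclude a point $x_0\in\Om\cap\pa D$ with $F(x_0,u(x_0),0)\ne0$. Take the largest ball $B_0\subset D$ centred at a point of $D$ very close to $x_0$. It touches $\pa D$ at a point close to $x_0$. So we may assume that $x_0\in\pa B_0$, and also that $x_0=0$. The substitution
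\[ (u,v,A,F)\mapsto\big(-v,\,-u,\,-A(x,-\xi),\,-F(x,-r,-\xi)\big) \]
preserves the hypotheses, so we may assume $F_0=F(0,u(0),0)>0$.

For $y\in\ov{B_0}$ the segment $[0,y]$ lies in $\ov D$. Since $u(0)=v(0)$, Proposition \ref{key} gives
\begin{equation}\label{flat}
v(y)\ge v(0)-C|y|^{k+1}\qquad\text{for }y\in\ov{B_0}\text{ near }0.
\end{equation}
Let $e$ be the inner unit normal to $B_0$ at $0$. For small $r>0$ consider
\[ B'=B_r(re)\subset B_0,\qquad\psi(y)=(r/2)^k-|y-re/2|^k. \]
On $\pa B'$ we have $|y-re/2|^2=r^2/4+|y|^2/2$. By convexity of $\tau\mapsto\tau^{k/2}$, and since $|y|\le2r$,
\[ \psi(y)\le-\frac k4\Big(\frac r2\Big)^{k-2}|y|^2\le-C|y|^{k+1}\qquad\text{on }\pa B' \]
if $r$ is small. So $v\ge v(0)+\psi$ on $\pa B'$ by \eqref{flat}. By (A2), the field $A(y,\na\psi)$ is Lipschitz in $B'$, and its divergence is bounded by $Cr^{(k-1)(m-1)-1}\le Cr$. Since $\na v(0)=0$, for small $r$ we have
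\[ -\dv A(y,\na\psi)<F_0/2\le-\dv A(y,\na v)\qquad\text{in }B'. \]
Testing with $(v(0)+\psi-v)^+$, we find $v\ge v(0)+\psi$ in $B'$. But $\psi(0)=0$ and $\pa_e\psi(0)>0$, whence $\pa_ev(0)>0$. This contradicts Lemma \ref{crit}.

Finally, if $\Om\cap\pa D=\emptyset$, then $D=\emptyset$ or $D=\Om$ by connectedness.\QED

\section{Monotone solutions and the critical set}
Let $u$ be as in Theorem \ref{deriv}, and set $h=\pa_eu$ and $D=\{h>0\}$. On the open set $\{\na u\ne0\}$ the equation is locally uniformly elliptic. There $u$ is of class $C^2$, and in the weak sense
\begin{equation}\label{lin}
\mathcal L(\pa_iu)=-F'(u)\,\pa_iu,\qquad\mathcal L\psi:=\dv\big(DA(\na u)\na\psi\big),
\end{equation}
with $F'(u)$ locally bounded. The weak Harnack inequality, applied as in Lemma \ref{crit}, shows that $\na u=0$ on $\Om\cap\pa D$.

\begin{Lemma}\label{cone}
Suppose that $\ov{B_{2R}}\subset\Om$ and $F(u)\neq0$ on $\ov{B_{2R}}$. Then there is $K>0$ such that $|\na u|\le Kh$ in $D\cap B_R$.
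\end{Lemma}
\textbf{Proof.} Let $\theta=(m-1)/2$, let $k>1/\theta$ be an even integer, and put $\Phi(\xi)=|\xi|+|\xi|^{1+\theta}$. Given $x_1\in D\cap B_R$, consider
\[ \Psi=\Phi(\na u)-Kh-|x-x_1|^k\qquad\text{on }\ov D\cap\ov{B_{2R}}. \]
It suffices to prove that $\Psi\le0$ for $K$ large, independently of $x_1$.

Suppose that $\Psi$ has a positive maximum at $\bar x$, and write $s=|\na u|$. Then $s(\bar x)>0$, so $\bar x\in D$. Also $h(\bar x)\le C/K$. Since $s=0$ on $\ov D\cap\{h=0\}$, compactness shows that $s(\bar x)\to0$ as $K\to\infty$, uniformly in $x_1$. Near $\bar x$ we have $\Psi>0$, and thus
\[ Kh+|x-x_1|^k\le2s. \]
In particular $\bar x\in B_{2R}$ for large $K$.

We now work near $\bar x$. Put $S=s^{m-2}|D^2u|$. The equation and (A2) give $S\ge c|F(u)|\ge c$. Since $D^2\Phi(\xi)\ge c|\xi|^{\theta-1}I$, \eqref{lin} and (A1) imply
\[ \mathcal L\Phi(\na u)\ge cs^{\theta+m-3}|D^2u|^2-Cs=cs^{-\theta}S^2-Cs. \]
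Moreover $|\mathcal L(Kh)|\le CKh\le Cs$, and by (A2),
\[ \big|\mathcal L|x-x_1|^k\big|\le Cs^{m-1-2/k}+Cs^{-1/k}S. \]
As $1/k<\theta$ and $S\ge c$, we obtain $\mathcal L\Psi\ge1$ weakly near $\bar x$ when $K$ is large. By the strong maximum principle $\Psi$ is constant near $\bar x$, which is incompatible with $\mathcal L\Psi\ge1$.\QED

\textbf{Proof of Theorem \ref{deriv}}: Suppose that $\Om\cap\pa D$ contains a point, say $0$. Then $\na u(0)=0$, so $F(u(0))\neq0$, and Lemma \ref{cone} applies in a small ball $B=B_R(0)$. Put $H=h^{m-1}$ and $\sigma=A(\na u)$. In $D\cap B$,
\[ \pa_e\sigma=b\na H,\qquad b=\frac{h^{2-m}}{m-1}DA(\na u). \]
Since $h\le|\na u|\le Kh$, the matrix $b$ is bounded and uniformly elliptic. We set $b=I$ outside $D$. By \eqref{lin}, $\dv(b\na H)$ is bounded in $D\cap B$. Testing with $\eta^2(H-\e)^+$, where $\eta\in C_c^\infty(B)$, and letting $\e\to0$, we get $H\in W^{1,2}_{loc}(B)$.

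We claim that $\pa_e\sigma=b\na H$ in the sense of distributions in $B$. In $B\setminus\ov D$ both sides vanish, because $u$ is locally independent of the direction $e$ there. Each component $\sigma_i$ is continuous and vanishes on $\pa D$. So its truncation $\operatorname{sign}(\sigma_i)(|\sigma_i|-\e)^+$ vanishes near $\pa D$, and has $e$-derivative $\mathbf 1_{\{|\sigma_i|>\e\}}(b\na H)_i$. Let $\e\to0$. Since $\pa_e\sigma_i=0$ a.e. on $D\cap\{\sigma_i=0\}$, the claim follows.

Differentiating the equation in the direction $e$, we obtain
\[ -\dv(b\na H)=\pa_e[F(u)]\ge-Ch\ge-CH\qquad\text{in }B, \]
where we used $m\le2$. As $H\ge0$ and $H(0)=0$, the weak Harnack inequality gives $H\equiv0$ near $0$. This contradicts $0\in\pa D$.\QED

\textbf{Proof of Corollary \ref{cor2}}: On each of the convex sets $\Om\cap\{\pm x_i>0\}$, the derivative $\pa_iu$ has a sign. It is not identically zero there, because $u$ is positive and vanishes on $\pa\Om$. By Theorem \ref{deriv}, $\pa_iu\ne0$ when $x_i\ne0$. Hence $\na u\neq0$, and $u$ is $C^2$, in $\Om\setminus\{0\}$. The interior maximum point of $u$ must then be the origin.\QED

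\section{Measurable sources}
Let $u,v$ be as in Theorem \ref{meas}. Fix a ball $B\Subset\Om$ and put
\[ w=v-u,\qquad\omega=(|\na u|+|\na v|)^{m-2}. \]
Since $m\ge2$, the weight $\omega$ is bounded in $B$.

\begin{Lemma}\label{FK}
There are $\theta,\e_0,C>0$ with the following property. If $\varphi$ is Lipschitz with compact support in $B$, and vanishes outside a set $S$ with $|S|\le\e_0$, then
\[ \int\varphi^2\le C|S|^\theta\int\omega|\na\varphi|^2. \]
\end{Lemma}
\textbf{Proof.} Let $\psi$ be Lipschitz with compact support in $B$. Testing the equation for $v$ with $\psi^2$, and using $f_2\ge c$ and the Cauchy--Schwarz inequality, we get
\begin{equation}\label{hardy}
\int\psi^2\le C\int|\na v|^{2m-2}|\na\psi|^2.
\end{equation}
Let $0<\la<1$. Since $\na v$ is H\"older continuous, there are $\chi_1,\chi_2:B\to[0,1]$ with $|\na\chi_i|\le C\la^{-1/\alpha}$ such that
\begin{itemize}
\item $\chi_1=1$ where $|\na v|\le2\la$, and $\chi_1=0$ where $|\na v|\ge3\la$;
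\item $\chi_2=1$ where $|\na v|\ge2\la$, and $\chi_2=0$ where $|\na v|\le\la$.
\end{itemize}
Write $\mathcal E=\int\omega|\na\varphi|^2$. Applying \eqref{hardy} to $\chi_1\varphi$, we obtain
\[ \int\varphi^2\le\int\chi_1^2\varphi^2+\int\chi_2^2\varphi^2\le C\la^m\mathcal E+C\la^{-2/\alpha}\int\chi_2^2\varphi^2. \]
By the Faber--Krahn inequality,
\[ \int\chi_2^2\varphi^2\le C|S|^{2/N}\Big(\la^{2-m}\mathcal E+\la^{-2/\alpha}\int\varphi^2\Big). \]
With $\kappa=m+4/\alpha$, it follows that
\[ \int\varphi^2\le C\la^m\mathcal E+C|S|^{2/N}\la^{-\kappa}\Big(\mathcal E+\int\varphi^2\Big). \]
Choose $\la=|S|^{1/(N\kappa)}$. The last integral is absorbed when $|S|$ is small.\QED

\textbf{Proof of Theorem \ref{meas}}: Let $D=\{w>0\}$. Suppose that $x_0\in\Om\cap\pa D$, and take $B=B_r(x_0)\Subset\Om$. For $l>0$ and a cut-off function $0\le\eta\le1$ supported in $B$, put
\[ T_l=(l-w)^+,\qquad S_l=\{0<w<l\}\cap\operatorname{supp}\eta. \]
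We test the difference of the two equations with $\eta^2T_l$. On $\{w=0\}$ we have $\na w=0$, so this set does not contribute to the error terms. By \eqref{mono} and Young's inequality,
\begin{equation}\label{cacc}
\int\eta^2\omega|\na T_l|^2\le Cl^2(1+\|\na\eta\|_\infty^2)\,|S_l|.
\end{equation}
Note that $|S_\e|\to0$ as $\e\to0$. Hence the functions $\chi_\e=1-T_\e/\e$, which increase to $\mathbf 1_D$, satisfy $\int\eta^2\omega|\na\chi_\e|^2\to0$. For small $l$ we apply Lemma \ref{FK} to $\eta T_l\chi_\e$, which vanishes outside $S_l$, and let $\e\to0$. Using \eqref{cacc} again, we get
\[ \int_D\eta^2T_l^2\le Cl^2(1+\|\na\eta\|^2_\infty)\,|S_l|^{1+\theta}. \]
Let $l_j=l(1+2^{-j})/2$, $r_j=r(1+2^{-j})/2$ and $Y_j=|\{0<w<l_j\}\cap B_{r_j}(x_0)|$. The last inequality gives $Y_{j+1}\le C16^jY_j^{1+\theta}$, with $C$ independent of $l$. Since $Y_0\to0$ as $l\to0$, we can fix $l$ so that $Y_j\to0$. Then the open set $\{0<w<l/2\}\cap B_{r/2}(x_0)$ has measure zero, and so is empty. This contradicts $x_0\in\pa D$.\QED

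\textbf{Proof of Corollary \ref{cor1}}: If $f$ is locally Lipschitz, apply Theorem \ref{main} with $J=(0,\infty)$ and $F=\la_1f(x)r^{-\delta}+g(x,r)$. If $q\ge2$, then $v\in C^{1,\alpha}_{loc}(\Om)$ by \cite{L91}, and Theorem \ref{meas} applies. Clearly $u\equiv v$ forces $\la_1=\la_2$.\QED

\section{Counterexamples}
Throughout this section $1<p\le 3/2$ and $p'=p/(p-1)$. For the $p$-Laplacian, \eqref{mono} holds without any bound on $\xi,\zeta$. We use the interior and local boundary $C^{1,\alpha}$ estimates for $\De_p$ with bounded right-hand side \cite{L88}. By homogeneity, the exponent $\alpha$ does not depend on the size of the right-hand side.

\textbf{Proof of Theorem \ref{counter}(i)}: The function $u=-|x_1|^{p'}/p'$ solves $-\De_pu=1$. Let $\psi=((x_1-1/2)^+)^2$, and let $v_\e$ solve $-\De_pv_\e=1$ with $v_\e-u-\e\psi\in W^{1,p}_0(Q)$. By weak comparison, $w_\e=(v_\e-u)/\e$ takes values in $[0,1]$. Hence $v_\e\to u$ in $C^1_{loc}(Q)$, and $v_\e>u$ by Theorem \ref{main}.

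Put $\omega_\e=(|\na u|+|\na v_\e|)^{p-2}$, which is uniformly bounded on the support of $\psi$. Testing with $w_\e-\psi$ gives
\[ \int_Q\omega_\e|\na w_\e|^2\le C\int_Q\omega_\e|\na\psi|^2\le C. \]
Since $\na v_\e$ is bounded in $L^p(Q)$, H\"older's inequality shows that $w_\e$ is bounded in $W^{1,p}(Q)$. Along a sequence, $w_\e\to w_0$ weakly in $W^{1,p}(Q)$ and strongly in $L^p(Q)$. Here $w_0\ge0$ and $w_0-\psi\in W^{1,p}_0(Q)$, so $w_0\not\equiv0$. Fix a closed cube $Q'\subset Q$, centred at $0$, on which $w_0\not\equiv0$.

By lower semicontinuity on compact subsets of $Q\cap\{x_1\ne0\}$,
\[ \int_Q|x_1|^{\frac{p-2}{p-1}}|\na w_0|^2<\infty. \]
For $|x_1|<1/2$, $w_0$ vanishes on the faces $x_2=\pm1$. Poincar\'e's inequality in the variable $x_2$ therefore gives
\[ \int_{Q\cap\{|x_1|<1/2\}}|x_1|^{\frac{p-2}{p-1}}w_0^2<\infty. \]
This weight is not integrable near $x_1=0$ when $p\le3/2$. Hence $\operatorname{ess\,inf}_{Q'}w_0=0$, and so $\inf_{Q'}w_\e\to0$. Meanwhile $\|w_\e\|_{L^1(Q')}\to\|w_0\|_{L^1(Q')}>0$.\QED

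For part (ii) we take $p<3/2$. We construct a solution of two variables with many short critical segments, accumulating at the origin. In three dimensions these segments become strips on which the difference of two nearby solutions is very small. The strips then screen the axis from the boundary data.

In $\R^2$ let
\[ S_r=(-r,r)^2,\qquad\mathcal A=S_2\setminus\ov{S_1},\qquad\phi_0(x)=|x|^{p'}/p'. \]
Then $\De_p\phi_0=2$. In $\mathcal A$ we have $|\na\phi_0|\ge1$ and $D^2\phi_0\ge I$. For a large integer $n$ we tile $\mathcal A$ by squares $Q_y$ of side $1/n$ and centre $y$, and put
\[ r_1=\frac1{4n},\qquad\varrho=r_1^{1+\frac2{p-1}},\qquad B_y=B_{r_1}(y),\qquad I_y=\{|x_1-y_1|\le\varrho/2,\ x_2=y_2\}. \]
From now on $c,C,L$ depend only on $p$, while $C_n$ may depend on $n$.

\begin{Lemma}\label{constr}
For all large $n$ there is $\phi\in C^{1,\alpha}_{loc}(\R^2)$ such that
\begin{enumerate}
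\item[(a)] $\phi(2x)=2^{p'}\phi(x)$ and $c\le\De_p\phi\le C_n$ in $\R^2$;
\item[(b)] $|\na\phi|\le L$ in $S_2$, and $\phi=\phi_0$ in $\mathcal A\setminus\bigcup_yB_y$;
\item[(c)] $|\na\phi(x)|\le C_n\dist(x,I_y)^{1/(p-1)}$ in each $B_y$.
\end{enumerate}
\end{Lemma}
\textbf{Proof.} We first work in one square $Q_y$. Write $r=|x-y|$, $d=\dist(x,I_y)$ and $L_0=\sup_{S_2}|\na\phi_0|$.

\textbf{Step I}: \emph{A lower barrier.} Let $0\le\chi\le1$ be smooth, with $\chi=1$ on $[0,1/4]$ and $\chi=0$ on $[1/2,\infty)$. For $r\ge\varrho$ define
\[ \Gamma(r)=-\Gamma_0\int_r^\infty(\varrho/\tau)^{p-1}\chi(\tau/r_1)\,d\tau,\qquad\Gamma_0=8L_0+4,\qquad\phi_1=\phi_0+\Gamma(r). \]
Then $0\le\Gamma'\le\Gamma_0$, and $\Gamma'\ge\Gamma_0/2$ on $[\varrho,2\varrho]$. By the choice of $\varrho$, $\Gamma''\ge-(p-1)\Gamma'/r-Cr_1$. So every symmetric matrix $a$ with $(p-1)I\le a\le I$ satisfies
\[ \tr(aD^2\phi_1)\ge2(p-1)-Cr_1\ge p-1. \]
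For $\e>0$ we have
\[ \dv\big((\e+|\na\phi_1|^2)^{\frac{p-2}2}\na\phi_1\big)=(\e+|\na\phi_1|^2)^{\frac{p-2}2}\tr(aD^2\phi_1) \]
with such a matrix $a$, and $|\na\phi_1|\le L_0+\Gamma_0$. Letting $\e\to0$, we obtain $\De_p\phi_1\ge c$ weakly in $\{r>\varrho\}$, for some $c\in(0,2)$.

Next set
\[ c_y=\phi_0(y)+\Gamma(\varrho)+2L_0\varrho,\qquad\phi_2=c_y+\varrho\,\Big|\frac{x_2-y_2}{2\varrho}\Big|^{p'}. \]
The function $\De_p\phi_2$ is a positive multiple of $1/\varrho$, and hence exceeds $c$ for large $n$. On $\{r=\varrho\}$ we have $\phi_1<c_y\le\phi_2$. On $\{r=2\varrho\}$ we have $\phi_1\ge c_y+2\varrho>\phi_2$. Since $\Gamma(\varrho)\le-\Gamma_0\varrho/2$, we also have $\phi_2<\phi_0$ in $\{r\le2\varrho\}$. Define
\[ \underline\phi=\phi_2\ \text{ for }r\le\varrho,\qquad\underline\phi=\max\{\phi_1,\phi_2\}\ \text{ for }\varrho\le r\le2\varrho,\qquad\underline\phi=\phi_1\ \text{ for }r\ge2\varrho. \]
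Then $\De_p\underline\phi\ge c$, $|\na\underline\phi|\le C$ and $\underline\phi\le\phi_0$. Moreover $\underline\phi=\phi_0$ for $r\ge r_1/2$.

\textbf{Step II}: \emph{An upper barrier.} Let $\vartheta(\tau)=\tau^{p'}$ on $[0,1]$, extended to $[1,\infty)$ as an affine function so that $\vartheta\in C^1$. Put $\phi_3=c_y+M\varrho\,\vartheta(d/\varrho)$. We have $\underline\phi\le c_y+Cd$ in $Q_y$, and $\underline\phi\le c_y+\varrho(d/2\varrho)^{p'}$ for $d\le\varrho/2$. So $\underline\phi\le\phi_3$ if $M=M(p)$ is large. Since $|\na d|=1$ and $0\le\De d\le1/d$ off $I_y$, and $\na\phi_3=0$ on $I_y$, we have $\De_p\phi_3\le C/\varrho$. Thus $\ov\phi=\min\{\phi_0,\phi_3\}$ satisfies
\[ \De_p\ov\phi\le\La_n:=C/\varrho,\qquad|\na\ov\phi|\le L,\qquad\underline\phi\le\ov\phi. \]
In particular $\ov\phi=\phi_0$ for $r\ge r_1/2$.

\textbf{Step III}: \emph{An obstacle problem.} Let $\phi$ minimize
\[ \int_{B_y}\frac1p|\na\phi|^p+c\,\phi+(\La_n-c)(\phi-\ov\phi)^+ \]
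over $\phi_0+W_0^{1,p}(B_y)$, and extend it by $\phi_0$. The Euler--Lagrange equation shows that $c\le\De_p\phi\le\La_n$ in $B_y$, with $\De_p\phi=\La_n$ on $\{\phi>\ov\phi\}$ and $\De_p\phi=c$ on $\{\phi<\ov\phi\}$. Testing with $(\phi-\ov\phi)^+$ gives $\phi\le\ov\phi$. Testing with $(\varphi-\phi)^+$ gives $\varphi\le\phi$ for every $\varphi\in W^{1,p}(B_y)$ with $\varphi\le\ov\phi$ and $\De_p\varphi\ge c$.

The choice $\varphi=\underline\phi$ yields $\underline\phi\le\phi\le\ov\phi$. So $\phi=\phi_0$ for $r\ge r_1/2$, and $0\le\phi-c_y\le C_nd^{p'}$ near $I_y$. The choice $\varphi=\phi(\cdot+\zeta)-L|\zeta|$, with $\zeta$ small, yields $|\na\phi|\le L$. The interior gradient estimate in balls of radius $d/2$ now gives (c).

We do this in every square and extend $\phi$ to $\R^2$ by $\phi(2x)=2^{p'}\phi(x)$. This scaling preserves the bounds on $\De_p\phi$. The origin is removable, since $\na\phi$ is bounded near it.\QED

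\begin{Lemma}\label{cell}
Let $0<h\le\varrho/2$ and $R_{y,h}=\{|x_1-y_1|<\varrho/2,\ |x_2-y_2|<h\}$. For $\varphi\in W^{1,2}(Q_y)$,
\[ \int_{Q_y}\varphi^2\le\frac{C\log^2n}{n^2}\int_{Q_y}|\na\varphi|^2+\frac{C_n}h\int_{R_{y,h}}\varphi^2. \]
\end{Lemma}
\textbf{Proof.} We pass from $Q_y$ to the square $R_{y,\varrho/2}$ through at most $C\log n$ concentric squares, consecutive ones having comparable sides. In two dimensions, the mean of $\varphi$ changes by at most $C\|\na\varphi\|_{L^2(Q_y)}$ at each step. Integration in $x_2$ gives the same bound for the difference of the means over $R_{y,\varrho/2}$ and $R_{y,h}$. The square of the last mean is at most $(2\varrho h)^{-1}\int_{R_{y,h}}\varphi^2$. We conclude by Poincar\'e's inequality in $Q_y$.\QED

\textbf{Proof of Theorem \ref{counter}(ii)}: It suffices to take $N=3$, since dummy variables can be added. Write points as $(x,z)\in\R^2\times\R$, and set
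\[ \Om=S_4\times(0,1),\qquad u(x,z)=-\phi(x),\qquad f=\De_p\phi. \]
Let $v$ solve $-\De_pv=f$ with $v-u-\e z(1-z)\in W^{1,p}_0(\Om)$. Then $w=v-u$ satisfies $0\le w\le\e$ and $w\not\equiv0$, and it vanishes for $z=0$ and $z=1$. We show that $w=0$ on $\{x=0\}$ if $n$ is large and $\e$ is small.

For $j\ge0$ define $w_j(X)=2^{jp'}w(2^{-j}X)$ and $v_j=u+w_j$ on $S_4\times J_j$, where $J_j=(0,2^j)$. By Lemma \ref{constr}(a), $-\De_pv_j=f$. Put
\[ W_j=|\na u|+|\na v_j|,\qquad E_j=\int_{S_2\times J_j}W_j^{p-2}|\na w_j|^2,\qquad M_j=\sup_{S_4\times J_j}w_j. \]
Then $M_0\le\e$. Testing with $w-\e z(1-z)$ shows that $E_0\le C_n\e$.

\textbf{Step I}: \emph{Recursive inequalities.} Suppose $M_j\le1$. The $C^{1,\alpha}$ estimates, up to the flat ends where $v_j=u$, bound $w_j$ in $C^{1,\alpha}(\ov{S_2\times J_j})$ by $C_n$. By interpolation,
\[ |\na w_j|\le C_nM_j^\gamma\quad\text{in }S_2\times J_j,\qquad\gamma=\alpha/(1+\alpha), \]
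where $\gamma$ depends only on $p$. Suppose further that this bound is at most $\la_j$, where $0<\la_j\le1$ and $h:=\la_j^{p-1}\le\varrho/2$. We claim that
\begin{equation}\label{rec}
M_{j+1}^5\le C4^jE_j,\qquad E_{j+1}\le\Big(\frac{C\log^2n}{n^2}+C_n4^j\la_j^{3-2p}\Big)E_j.
\end{equation}

Since $W_j\le2L+1$, we have $\int_{S_2\times J_j}|\na w_j|^2\le CE_j$. Poincar\'e's inequality in $z$ then gives $\int_{S_2\times J_j}w_j^2\le C4^jE_j$. As $|\na w_j|\le1$, the fifth power of $\sup_{S_2\times J_j}w_j=2^{-p'}M_{j+1}$ is bounded by a constant times this integral. This proves the first inequality.

For the second, choose $\eta=\eta(x)$ with $\eta=1$ on $S_1$, $\eta=0$ on $\pa S_2$ and $|\na\eta|\le C$, which is constant on each disc $B_y$. Such a function is obtained by modifying $\min\{1,2-|x|_\infty\}$ in the discs $B_{2r_1}(y)$. Where $\na\eta\ne0$, we have $W_j\ge|\na\phi_0|\ge1$. Testing with $\eta^2w_j$ and rescaling, we get
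\begin{equation}\label{out}
E_{j+1}=2^{p'+3}\int_{S_1\times J_j}W_j^{p-2}|\na w_j|^2\le C\int_{\mathcal A\times J_j}w_j^2.
\end{equation}
On $R_{y,h}\times J_j$, Lemma \ref{constr}(c) gives $W_j\le C_n\la_j$. By Poincar\'e's inequality in $z$,
\[ \frac1h\sum_y\int_{R_{y,h}\times J_j}w_j^2\le\frac{4^j}h\sum_y\int_{R_{y,h}\times J_j}|\na w_j|^2\le\frac{C_n4^j\la_j^{2-p}}{h}E_j=C_n4^j\la_j^{3-2p}E_j. \]
Now apply Lemma \ref{cell} to $w_j(\cdot,z)$, sum over $y$ and integrate in $z$. With \eqref{out}, this proves \eqref{rec}.

\textbf{Step II}: \emph{Iteration.} Since $p<3/2$, we can fix $\theta\in(0,1/4)$, depending only on $p$, such that
\[ 4(4\theta)^{\gamma(3-2p)/5}\le1. \]
Next fix $n$ so large that the term $C\log^2n/n^2$ in \eqref{rec} is at most $\theta/2$. Let $\e_1>0$ be small, and take $\e$ so that $E_0\le\e_1$ and $M_0^5\le\e_1$. We claim that, with $C'=\max\{1,C/(4\theta)\}$,
\[ E_j\le\e_1\theta^j,\qquad M_j^5\le C'\e_1(4\theta)^j\qquad\text{for all }j\ge0. \]
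Suppose that this holds for some $j$. If $\e_1$ is small, independently of $j$, then Step I applies with $\la_j=C_n(C'\e_1(4\theta)^j)^{\gamma/5}$. By the choice of $\theta$,
\[ C_n4^j\la_j^{3-2p}\le C_n\e_1^{\gamma(3-2p)/5}\le\theta/2. \]
So \eqref{rec} gives the claim for $j+1$.

It follows that $0\le w(0,z)\le2^{-jp'}M_j\to0$ for every $z\in(0,1)$. Thus $u=v$ on the axis of $\Om$, although $u\le v$ and $u\not\equiv v$.\QED

\end{document}
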